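\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hN}{\widehat{\mathcal{N}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\mf}{\mathrm{mf}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Fold}{Fold}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tp}{top}

\numberwithin{equation}{section}
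\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[Hochster's $\theta$ pairing in the Grothendieck group]{On the vanishing of Hochster's $\theta$ pairing in the Grothendieck group of periodic complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Hochster's theta invariant of two modules over a hypersurface is the Euler characteristic of the two-periodic complex that computes their stable Tor. Walker proved that it vanishes for a large class of isolated singularities of even dimension.

We show that the vanishing takes place before Euler characteristics are taken. For every local hypersurface of even dimension with an isolated singularity, in any characteristic, this complex has class zero in the Grothendieck group of two-periodic complexes with finite length homology, a group that is in general not finitely generated. More precisely, in every dimension the complex is quasi-isomorphic to a two-periodic complex whose two terms have finite length, and in even dimension the two lengths agree. The proof uses a local Lefschetz theorem for the topological cyclic homology of complete intersections.
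\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $Q$ be a regular local ring and $f$ a non-zero element of its maximal ideal. We call $R=Q/f$ a \emph{hypersurface}, and we write $\fm$ for the maximal ideal of either ring and $k$ for the residue field. A \emph{periodic complex} is a pair of maps $P=(P_1\rightleftarrows P_0)$ between finitely generated modules whose two composites are zero. When its homology has finite length, we put
$$
\chi(P)=\len H_0(P)-\len H_1(P).
$$

Let $M$ and $N$ be finitely generated $R$-modules. A high even syzygy of $M$ is the cokernel of a matrix factorization of $f$ \cite{Eisenbud}. Reducing this factorization modulo $f$ gives an exact periodic complex $T(M)$ of free $R$-modules, unique up to homotopy equivalence, and
$$
H_i(T(M)\otimes_R N)\cong \Tor^R_{2j+i}(M,N) \quad\text{for } j\gg0 .
$$
If these modules have finite length, Hochster's \emph{theta invariant} \cite{Hochster} is
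$$
\theta^R(M,N)=\chi(T(M)\otimes_R N).
$$

Dao conjectured that $\theta^R$ is zero when $R$ is an isolated singularity of even dimension containing a field \cite[3.15]{Dao}, and Dao and Kurano posed the conjecture in arbitrary characteristic \cite[3.1]{DK}. The graded case is due to Moore, Piepmeyer, Spiroff and Walker \cite{MPSW}. Characteristic zero was treated by Buchweitz and van Straten \cite{BvS} and by Polishchuk and Vaintrob \cite{PV}. Walker \cite[1.2]{Walker} proved the vanishing when $Q$ comes from a smooth algebra over a perfect field on which $f$ has isolated critical points. He also covered certain rings of mixed characteristic in which $f$ is a uniformizer of the base.

Each of these results concerns one integer attached to the complex $T(M)\otimes_RN$. The complex has a finer additive invariant. For $g\in Q$, let $\mf^\fm(Q,g)$ be the category of matrix factorizations of $g$ that are contractible at every prime other than $\fm$. Brown, Miller, Thompson and Walker \cite{BMTW} factor the theta pairing as
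\begin{equation}\label{pairing}
K_0(\mf^\fm(Q,f))\times K_0(\mf^\fm(Q,-f))\xrightarrow{\ \otimes\ }K_0(\mf^\fm(Q,0))\xrightarrow{\ \chi\ }\Z .
\end{equation}
In their introduction they explain that one would like to prove vanishing theorems for the first map. They prove them only for the composite, because they could not show that $K_0(\mf^\fm(Q,0))$ is generated by the Koszul complex, and they suspected that it is not. The group is in fact large. It is $\Z\oplus H^3_\fm(Q)$ when $\dim Q=3$, and it has infinite rank when $Q$ contains $\bQ$ and $\dim Q\geq3$; see Proposition \ref{regular} and Remark \ref{size}.

We prove that the first map in \eqref{pairing} is already zero when $\dim R$ is even. This follows from a statement that does not mention Grothendieck groups.

\begin{defn}
A \emph{finite length model} of a periodic complex $P$ is a quasi-isomorphism $P\to P'$, where $P'$ is a periodic complex whose two terms have finite length.
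\end{defn}

A bounded complex with finite length homology always has such a model. A periodic one need not, even if its Euler characteristic is zero.

\begin{thm}\label{main}
Let $R$ be any hypersurface. Let $M$ and $N$ be finitely generated $R$-modules that have finite projective dimension at every prime other than $\fm$; this is automatic if $R$ is an isolated singularity. Then $T(M)\otimes_RN$ has a finite length model $P'$. If $\dim R$ is even, then
$$
\len P'_0=\len P'_1 .
$$
\end{thm}

\begin{cor}\label{maincor}
Let $E\in\mf^\fm(Q,f)$ and $F\in\mf^\fm(Q,-f)$. Let $\mathrm{Kos}$ be the $\Z/2$-graded Koszul complex on a regular system of parameters of $Q$. Then
$$
[E\otimes_QF]=\chi(E\otimes_QF)\cdot[\mathrm{Kos}]\quad\text{in } K_0(\mf^\fm(Q,0)).
$$
If $\dim R$ is even, then $[E\otimes_QF]=0$.
\end{cor}

We make no assumption on the characteristic, the residue field or the ramification of $Q$, and $Q$ need not be excellent. Applying $\chi$ gives $\theta^R(M,N)=0$ in even dimension. Since the theta invariant of a non-local ring with isolated singularities is a sum of local ones, this contains the main theorem of \cite{Walker}. In odd dimension, Corollary \ref{maincor} says that $\theta$ determines the whole class, so that the numerical vanishing theorem of \cite{BMTW} also holds in the Grothendieck group.

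The conclusion of Theorem \ref{main} is not a formal consequence of $\theta^R(M,N)=0$. Example \ref{sharp} gives modules over a four-dimensional hypersurface for which $\theta^R(M,N)$ is defined and equal to zero, but $T(M)\otimes_RN$ has no finite length model. In that example only $M$ satisfies the hypothesis of the theorem.

The main ingredient is valid for all complete intersections. For a scheme $Y$, let $Y[\e]$ be the derived scheme with structure sheaf $\cO_Y\oplus\cO_Y[1]$.

\begin{thm}\label{annihilate}
Let $Y$ be the punctured spectrum of a Noetherian local complete intersection. Every class of rank zero in $K_0(Y)$ annihilates the kernel of $K_0(Y[\e])\to K_0(Y)$.
\end{thm}

\section{Overview}

Let $n=\dim R$ and $Y=\Spec(R)\setminus\{\fm\}$. Theorem \ref{main} asks for the vanishing of two things: an obstruction to the existence of a model, and an Euler characteristic.

\subsection{The obstruction}
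The two maps of a periodic complex can be read as a differential and an action of an element $\e$ of degree one with $\e^2=0$. In this way $T(M)$ gives a perfect complex on $Y[\e]$, and hence a class $\zeta$ in the kernel of $K_0(Y[\e])\to K_0(Y)$. In Section \ref{sec:re} we show that a finite length model exists if $x\zeta=0$, where $x=[N]-\operatorname{rank}(N)\in K_0(Y)$. Thomason's localization theorem produces the model. Roberts and Srinivas \cite{RS} used that theorem in a similar way to construct modules of finite length and finite projective dimension.

\subsection{The vanishing of the obstruction}
The product $x\zeta$ can be computed by trace methods, since $Y[\e]$ is a nilpotent thickening of $Y$. The exterior powers of the cotangent complex of a complete intersection have large depth. This forces the trace of $x$ into cohomological degrees at least $(n-1)/2$, and that of $\zeta$ into degrees greater than $(n-1)/2$. The product then lies in degrees greater than $\dim Y=n-1$ and is zero.

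In characteristic zero this argument can be carried out in Hochschild homology (Section \ref{sec:zero}). In residue characteristic $p$ we use topological cyclic homology with its motivic filtration (Sections \ref{sec:motivic} and \ref{sec:p}). The vanishing below the middle degree is in the spirit of the Grothendieck--Lefschetz theorems and of the purity theorem of \v{C}esnavi\v{c}ius and Scholze \cite{CS}.

\subsection{The Euler characteristic}
The works cited above do not give $\theta^R(M,N)=0$ in the generality of Theorem \ref{main}, so we prove it in Section \ref{sec:euler}. We keep Walker's $K$-theoretic formula for $\theta$ and his passage to Bott inverted $K$-theory. In place of the cohomology of the Milnor fiber we use Gabber's affine Lefschetz theorem for $Q[1/f]$, which needs no base ring.

\section{Reinterpreting finite length models}\label{sec:re}

In this section $(R,\fm,k)$ is any Noetherian local ring of dimension $n$. We put $X=\Spec(R)$ and $Y=X\setminus\{\fm\}$.

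A spectrum is \emph{$c$-connective} if its homotopy groups vanish in degrees below $c$, and \emph{$c$-truncated} if they vanish in degrees above $c$. Complexes are regarded as spectra, with $H^s=\pi_{-s}$. For a Zariski sheaf of spectra $\cF$ on $X$ we put
$$
\cF_\fm=\fib(\cF(X)\to\cF(Y)).
$$
This is a finite limit of values of $\cF$ on affine open sets. If those values are $c$-connective, then Grothendieck's vanishing theorem and the descent spectral sequence show that $\cF(Y)$ is $(c-n+1)$-connective and that
\begin{equation}\label{bottom}
\pi_{c-n+1}\cF(Y)=H^{n-1}(Y,\pi_c\cF).
\end{equation}

\subsection{Relative $K$-theory}
For a commutative ring $A$, let $A[\e]=A\oplus A[1]$ be the trivial square-zero extension. We view it as a dg algebra with $|\e|=1$, or as the animated (simplicial) ring $A\otimes^{\mathbf L}_{\Z[t]}\Z$, where $t$ acts by zero on both factors. Let $K$ be the non-connective $K$-theory of perfect complexes, and put
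$$
\cN(V)=\fib\bigl(K(V[\e])\to K(V)\bigr),\qquad \cN_0(V)=\pi_0\cN(V).
$$
Then $\cN$ is a Zariski sheaf of $K$-modules, and it commutes with filtered colimits of rings. The map $V\to V[\e]$ has a retraction, so
$$
K_0(V[\e])=K_0(V)\oplus\cN_0(V)
$$
as $K_0(V)$-modules.

By a theorem of Lindenstrauss and McCarthy \cite[9.2, 5.7]{LM}, the spectrum $\cN(A)$ is the limit of a natural tower whose $r$-th layer, for $r\geq1$, has the form
\begin{equation}\label{layer}
\bigl(\THH(A)[2r]\bigr)_{hC_r}.
\end{equation}

\begin{lem}\label{basic}
\begin{enumerate}
\item $\cN(A)$ is $2$-connective, and $\pi_2\cN(A)\cong A$ naturally in $A$.
\item If a prime $p$ is nilpotent in $A$, then $\cN(A)$ is $p$-complete.
\item $\cN_0(Y)\cong\pi_{-1}\cN_\fm$. This group is zero if $n\leq2$, and it does not change when $R$ is completed. It is $p$-power torsion if $k$ has characteristic $p>0$.
\end{enumerate}
\end{lem}

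\begin{proof}
The layer \eqref{layer} is $2r$-connective, which gives (1). In case (2), each homotopy group of each layer is killed by a power of $p$, and only finitely many layers contribute to a given degree.

The isomorphism in (3) follows from (1), as does the vanishing for $n\leq2$. The category of perfect $R[\e]$-modules supported at $\fm$ is generated by a Koszul complex, and the endomorphism algebra of that complex is not changed by completion. The same holds for $R$, so $\cN_\fm$ is not changed either. Finally, $\THH$ is quasi-coherent, so the homotopy groups of $\THH_\fm$ are $\fm$-power torsion. The functor $(-)_\fm$ commutes with homotopy orbits, and the last assertion follows from \eqref{layer}.
\end{proof}

\subsection{Mixed complexes}
A \emph{mixed complex} is a dg $R[\e]$-module $C$ that is finitely generated over $R$. Its \emph{folding} is the periodic complex
$$
\Fold(C)=(C_{\mathrm{odd}}\rightleftarrows C_{\mathrm{even}})
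$$
with differential $d+\e$. Folding is an exact functor. If $C$ is acyclic, then so is $\Fold(C)$: the component of lowest degree of a cycle is a $d$-cycle, and so can be removed by subtracting a boundary. The folding of $R[\e]\otimes_RL$ is acyclic for every bounded complex $L$ of finitely generated modules. Hence so is the folding of a finite semi-free $R[\e]$-module.

\begin{defn}
If $C|_Y$ is a perfect complex on $Y[\e]$, we write $o(C)\in\cN_0(Y)$ for the second component of its class in $K_0(Y)\oplus\cN_0(Y)$.
\end{defn}

\begin{lem}\label{model}
If $C|_Y$ is perfect and $o(C)=0$, then $\Fold(C)$ has a finite length model.
\end{lem}

\begin{proof}
The class of $C|_Y$ lies in $K_0(Y)$. Its negative is the class of a perfect complex on $Y$, which we extend to a bounded complex $L$ of finitely generated $R$-modules. Then $C'=C\oplus(R[\e]\otimes_RL)$ restricts to a perfect complex of class zero in $K_0(Y[\e])$.

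By Thomason's localization theorem \cite[5.2.2, 5.2.3]{TT}, in the general form of \cite[2.1]{Neeman}, there are a perfect $R[\e]$-module $G$ and a morphism $G\to C'$ that is an isomorphism on $Y$. As $R$ is local, we may take $G$ to be finite semi-free and the morphism to be a map of dg modules. Its cone $D$ is a mixed complex with finite length homology. The inclusions
$$
\Fold(C)\to\Fold(C')\to\Fold(D)
$$
have acyclic cokernels.

Let $Z_i$ and $B_i$ be the cycles and boundaries of $D$. By the Artin--Rees lemma there is a $c\geq0$ such that $\fm^{t+c}D_i\cap Z_i\subseteq\fm^tB_i$ for all $i$ and all $t\geq0$. Choose $h$ with $D_i=0$ for $i\geq h$. For $i\leq h$ put $t_i=c(h-i)$, and for $i<h$ put
$$
D'_i=\fm^{t_i}D_i+d(\fm^{t_{i+1}}D_{i+1}).
$$
Then $D'$ is stable under $d$. It is stable under $\e$ because $t_i\geq t_{i+1}$ and $\e d=-d\e$. It is acyclic because
$$
\fm^{t_i}D_i\cap Z_i\subseteq d(\fm^{t_{i+1}}D_{i+1}).
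$$
So $\Fold(D)\to\Fold(D/D')$ is a quasi-isomorphism, and $D/D'$ has finite length.
\end{proof}

For a periodic complex $P$ with maps $a:P_1\to P_0$ and $b:P_0\to P_1$, let $C(P)$ be the mixed complex in degrees $1$ and $0$ with $d=a$ and $\e=b$. Then $\Fold(C(P))=P$, and $C(P)\otimes^{\mathbf L}_{R[\e]}R$ is the complex
$$
\cdots\xrightarrow{a}P_0\xrightarrow{b}P_1\xrightarrow{a}P_0\to0.
$$
A bounded below $R[\e]$-module is perfect if and only if its base change to $R$ is perfect. Hence, for an open set $V\subseteq X$:
\begin{equation}\label{perfect}
\begin{gathered}
C(P)|_V \text{ is perfect if and only if $P$ is exact on $V$}\\
\text{and $\coker(a)$ has finite projective dimension on $V$.}
\end{gathered}
\end{equation}

\begin{prop}\label{reduction}
Let $R$ be a complete intersection for which Theorem \ref{annihilate} holds. Let $T$ be an exact periodic complex of free $R$-modules whose cokernels are locally free on $Y$. Let $N$ be a finitely generated module that has finite projective dimension on $Y$. Then $T\otimes_RN$ has a finite length model.
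\end{prop}

\begin{proof}
By \eqref{perfect}, $C(T)$ is perfect on $Y$, and hence so is $C(T)\otimes_RN$. If $n\leq2$, then $\cN_0(Y)=0$ and Lemma \ref{model} applies to $C(T)\otimes_RN$.

If $n\geq3$, then $Y$ is connected, so $N$ has a constant rank $r$ on $Y$. Put $x=[N|_Y]-r$ and
$$
C=C(T)\otimes_R(N\oplus R^r[1]).
$$
Then $o(C)=x\cdot o(C(T))=0$, so $\Fold(C)$ has a finite length model. But $\Fold(C)$ is the direct sum of $T\otimes_RN$ and an exact complex.
\end{proof}

\subsection{The case of a regular ring}
We record that, over a regular ring, $o$ is exactly the information that $\chi$ forgets. Let $Q$ be a regular local ring with punctured spectrum $U$. Cartan--Eilenberg resolutions over $Q$ are finite, and exact periodic complexes of free modules are contractible. So the homotopy category of $\mf^\fm(Q,0)$ is equivalent to the derived category of periodic complexes with finite length homology. Under this equivalence $\mathrm{Kos}$ corresponds to $k$, placed in even degree.

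A periodic complex with finite length terms has a finite filtration whose quotients are $k$ or $k[1]$. Therefore
\begin{equation}\label{koszul}
[P]=\chi(P)\cdot[\mathrm{Kos}]\quad\text{whenever $P$ has a finite length model.}
\end{equation}
By \eqref{perfect}, the class $o(P):=o(C(P))\in\cN_0(U)$ is defined for every $P$ with finite length homology.

\begin{prop}\label{regular}
A periodic complex $P$ of $Q$-modules with finite length homology has a finite length model if and only if $o(P)=0$. Moreover
$$
(\chi,o):K_0(\mf^\fm(Q,0))\to\Z\oplus\cN_0(U)
$$
is an isomorphism. If $\dim Q=3$, then $\cN_0(U)\cong H^3_\fm(Q)$.
\end{prop}

\begin{proof}
The invariant $o$ is additive on short exact sequences. It vanishes if $P$ has finite length terms. It also vanishes if $P$ is exact, since then $C(P)$ is perfect on $\Spec(Q)$ and $\cN_0(Q)=0$. Taking mapping cones, we see that $o$ is invariant under quasi-isomorphism. The first assertion now follows from Lemma \ref{model}, and the injectivity of $(\chi,o)$ follows from \eqref{koszul}.

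For surjectivity, represent a given element of $\cN_0(U)$ by a perfect complex on $U[\e]$, and extend it to a mixed complex $C$. Let $G\to C$ be a semi-free resolution with finitely many generators in each degree. Let $G'\subseteq G$ be spanned by the generators of degree at most $j$, where $j$ is large and odd. Then $G/G'$ is zero in degrees at most $j$ and has no homology above degree $j+2$. After truncation it is $C(P)[j+1]$ for a periodic complex $P$, and $P$ is exact on $U$ by \eqref{perfect}. Since $o(G')=0$, we get $o(P)=o(C)$. As $(\chi,o)[\mathrm{Kos}]=(1,0)$, the map is onto.

If $\dim Q=3$, then \eqref{bottom} and Lemma \ref{basic}(1) give $\cN_0(U)=H^2(U,\cO_U)=H^3_\fm(Q)$.
\end{proof}

\section{Vanishing of the obstruction in characteristic zero}\label{sec:zero}

In this section and the next two, $R$ is a local complete intersection of dimension $n$. We write $L_A$ for the cotangent complex of $A$ over $\Z$, and $\bigwedge^j$ for derived exterior powers. The following lemma is the source of all our estimates.

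\begin{lem}\label{depth}
We have $H^s_\fm(\bigwedge^jL_R)=0$ for $s<n-j$, and $H^s_\fm(\bigwedge^jL_{R[\e]})=0$ for $s<n-j-1$.
\end{lem}

\begin{proof}
The complex $L_R$ has Tor-amplitude in homological degrees $[0,1]$ by \cite[1.2]{Avramov}. The same holds for $L_{R[\e]}$ over $R[\e]$, because $R[\e]$ is the derived zero locus of one element of $R$. So $\bigwedge^jL_R$ has Tor-amplitude $[0,j]$ over $R$, and $\bigwedge^jL_{R[\e]}$ has Tor-amplitude $[0,j+1]$ over $R$. Since $R$ is Cohen--Macaulay, local cohomology is the derived tensor product with $H^n_\fm(R)[-n]$.
\end{proof}

\begin{prop}\label{charzero}
Theorem \ref{annihilate} holds if $R$ contains $\bQ$.
\end{prop}

\begin{proof}
Hochschild and negative cyclic homology are taken over $\bQ$. By Goodwillie's theorem \cite{Goodwillie} (see also \cite{DGM}), the trace identifies $\cN(Y)$ with the fiber of $\HC^-(Y[\e])\to\HC^-(Y)$. We have
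$$
\HH(Y[\e])=\HH(Y)\otimes\HH(\bQ[\e]),
$$
and $\HH(\bQ[\e])$ is the de Rham algebra on $\e$ and $d\e$. As a complex with circle action, its reduced part is freely generated by the elements $\e(d\e)^{r-1}$ of degree $2r-1$, for $r\geq1$. The homotopy fixed points of an induced object map split injectively to the object. It follows that
\begin{equation}\label{formula}
\cN(Y)\simeq\bigoplus_{r\geq1}\HH(Y)[2r],
\end{equation}
and that the Dennis trace embeds $\cN_0(Y)$ in $\pi_0$ of the relative Hochschild homology $\bigoplus_{e\geq1}\HH(Y)[e]$. The Dennis trace is multiplicative. So it is enough to show that the trace of a class $x$ of rank zero annihilates $\HH_{-e}(Y)$ for each $e\geq1$.

Write $L=L_R|_Y$. The Hochschild--Kostant--Rosenberg decomposition is multiplicative and gives
$$
\HH_{-e}(Y)=\bigoplus_{i\geq0}H^{i+e}(Y,\textstyle\bigwedge^iL).
$$
For $s\geq1$ we have $H^s(Y,\bigwedge^iL)=H^{s+1}_\fm(\bigwedge^iL_R)$. This is zero if $s+i<n-1$, by Lemma \ref{depth}, and it is zero if $s>n-1$.

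The component of $x$ in $H^0(Y,\cO_Y)$ is its rank, which is zero. So $x$ has a non-zero component in $H^j(Y,\bigwedge^jL)$ only if $2j\geq n-1$. Likewise $H^{i+e}(Y,\bigwedge^iL)$ is non-zero only if $2i+e\geq n-1$. The product of two such components has cohomological degree
$$
j+i+e\geq n-1+e/2>n-1,
$$
and is therefore zero.
\end{proof}

\begin{rem}\label{size}
Let $Q$ be a regular local ring of dimension $d$ containing $\bQ$. The modules $\Omega^j_{Q/\bQ}$ are flat, so \eqref{formula} and Proposition \ref{regular} give
$$
K_0(\mf^\fm(Q,0))\cong\Z\oplus\bigoplus_{r\geq1}H^d_\fm\bigl(\Omega_{Q/\bQ}^{d-1-2r}\bigr).
$$
For $d\geq3$ the second summand is an infinite dimensional $\bQ$-vector space.
\end{rem}

\section{The motivic filtration (following Bhatt, Morrow and Scholze)}\label{sec:motivic}

Assume now that $k$ has characteristic $p>0$. The symbols $\TC$, $\TC^-$ and $\TP$ denote the $p$-completed theories, while $\THH$ is not completed. We use the following results, in which $A$ is an animated ring.

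\begin{enumerate}
\item[(a)] $\TC(A)$ has a natural, multiplicative, complete filtration $\Fil^i\TC(A)$, $i\geq0$, with graded pieces $\Z_p(i)(A)[2i]$. These functors depend only on the derived $p$-completion of $A$. As functors to $p$-complete spectra they commute with sifted colimits. The complex $\Z_p(i)(A)$ has no cohomology above degree $i+1$, and $\Fil^i\TC(A)$ is $(i-1)$-connective. See \cite[1.12]{BMS} and \cite[5.1, 5.33]{AMMN}.

\item[(b)] If $(A,I)$ is a Henselian pair of ordinary rings, with $A$ and $A/I$ both $p$-complete, then the fiber of $\Z_p(i)(A)\to\Z_p(i)(A/I)$ has no cohomology above degree $i$ \cite[5.2]{AMMN}.

\item[(c)] Let $\Delta\{i\}$ denote Nygaard-completed absolute prismatic cohomology with its $i$-th twist. It has a complete filtration $\mathrm N^{\geq j}\Delta\{i\}$, $j\geq0$, whose graded pieces $\mathrm N^j$ do not depend on $i$, and $\Z_p(i)$ is the fiber of a natural map $\mathrm N^{\geq i}\Delta\{i\}\to\Delta\{i\}$. Each $\mathrm N^j(A)$ is naturally a finite extension of complexes $(\bigwedge^lL_A)^\wedge_p[-l]$ and $(\bigwedge^lL_A)^\wedge_p[-l-1]$ with $l\leq j$. See \cite[\S5.5, \S7.4]{BL}. In particular $\Z_p(i)$, and hence $\Fil^i\TC$, is a Zariski sheaf.

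\item[(d)] A sheaf on quasisyntomic rings is determined by its values on quasiregular semiperfectoid rings; the passage from the latter to the former is called \emph{unfolding}. On quasiregular semiperfectoid rings, $\THH^\wedge_p$, $\TC^-$ and $\TP$ have homotopy only in even degrees. Their groups $\pi_{2i}$ unfold to $\mathrm N^i$, $\mathrm N^{\geq i}\Delta\{i\}$ and $\Delta\{i\}$, and $\Fil^i\TC$ is the unfolding of
$$
\fib(\varphi-\mathrm{can}:\tau_{\geq2i}\TC^-\to\tau_{\geq2i}\TP).
$$
See \cite[1.12, \S7]{BMS}. The $p$-completion of the coordinate ring of an affine open subset of $X$ is quasisyntomic.

\item[(e)] If $A$ is a local ring with residue characteristic $p$, then $\Z_p(0)(A)$ has no cohomology in negative degrees and $H^0(\Z_p(0)(A))=\Z_p$. If $A$ is a field or a discrete valuation ring of characteristic $p$, then $H^2(\Z_p(1)(A))$ is the Tate module $T_p\Br(A)$ \cite[7.16, 7.17]{BMS}.
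\end{enumerate}

For a Zariski sheaf $\cF$ on $X$, we write $\tp(\cF)\leq h$ if $\cF_\fm$ is $h$-truncated. This condition is preserved by extensions and by limits. If $\cF$ is $p$-complete and $\tp(\cF/p)\leq h$, then $\tp(\cF)\leq h$ and $\pi_h\cF_\fm$ has no $p$-torsion.

\begin{lem}\label{top}
Each of the sheaves $\mathrm N^j$, $\mathrm N^{\geq i}\Delta\{i\}$, $\Delta\{i\}$ and $\Z_p(i)$ on $X$ satisfies $\tp(\cF/p)\leq1-n$. The sheaf $V\mapsto\Z_p(i)(V[\e])$ satisfies $\tp(\cF/p)\leq2-n$.
\end{lem}

\begin{proof}
Modulo $p$, the $p$-completions in (c) have no effect, and the sheaves built from $L$ are quasi-coherent. By Lemma \ref{depth},
$$
\tp\bigl(\textstyle\bigwedge^lL_R[-l]/p\bigr)\leq1-n\quad\text{and}\quad\tp\bigl(\textstyle\bigwedge^lL_{R[\e]}[-l]/p\bigr)\leq2-n.
$$
By (c), all the sheaves in question are obtained from these by extensions and limits.
\end{proof}

Put
$$
\Fil^i\hN(V)=\fib\bigl(\Fil^i\TC(V[\e])\to\Fil^i\TC(V)\bigr),\qquad\hN=\Fil^0\hN .
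$$
This is a filtered module over $\Fil^*\TC$. By the theorem of Dundas, Goodwillie and McCarthy \cite{DGM}, the cyclotomic trace identifies $\hN$ with the $p$-completion of $\cN$. The trace is multiplicative \cite{BGT}, so this identification is compatible with the actions of $K$ and $\TC$.

\begin{lem}\label{conn}
If $A$ is a Noetherian ring, then $\Fil^i\hN(A)$ is $(i+1)$-connective.
\end{lem}

\begin{proof}
We may assume that $A$ is $p$-complete. Let $A\oplus A^m$ be the trivial square-zero extension by a free module. By (b), the fiber of $\Z_p(j)(A\oplus A^m)[2j]\to\Z_p(j)(A)[2j]$ is $j$-connective. Together with (a), this shows that the fiber $\Phi_m$ of the split surjection
$$
\Fil^i\TC(A\oplus A^m)\to\Fil^i\TC(A)
$$
is $i$-connective.

The bar construction presents $A[\e]$ as the realization of a simplicial ring that is $A\oplus A^m$ in degree $m$. By (a), $\Fil^i\hN(A)$ is the $p$-completed realization of $\Phi_\bullet$. Since $\Phi_0=0$, this realization is $(i+1)$-connective.
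\end{proof}

\section{Vanishing of the obstruction in residue characteristic $p$}\label{sec:p}

We keep the notation of Section \ref{sec:motivic}.

\subsection{A Lefschetz theorem}

\begin{thm}\label{lefschetz}
Assume that $R$ is complete and $n\geq3$, and put $b=\lfloor n/2\rfloor$. If $x\in K_0(Y)$ has rank zero, then its trace in $\pi_0\TC(Y)$ lifts to $\pi_0\Fil^b\TC(Y)$.
\end{thm}

\begin{proof}
Write $\TC^{<b}=\TC/\Fil^b\TC$, and let $\bar x$ be the image of $x$ in $\pi_0\TC^{<b}(Y)$. We must show that $\bar x=0$.

\smallskip
\emph{Step 1: $\bar x$ extends to $X$.} We show that its boundary $\partial\bar x\in\pi_{-1}(\TC^{<b})_\fm$ is zero. For $e\geq0$, put
$$
G_e=\mathrm{Map}(S^{2e+1}_+,\THH)^{hS^1}.
$$
This is a finite extension of the sheaves $\THH[-2j]$ with $0\leq j\leq e$, and $\TC^-=\lim_e(G_e)^\wedge_p$. On a quasiregular semiperfectoid ring, $(G_e)^\wedge_p$ is even, and its $\pi_{2i}$ has a finite filtration with quotients $\pi_{2j}\THH^\wedge_p$ for $i\leq j\leq i+e$. The transition maps are surjective on homotopy groups.

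For $G$ equal to $\TC^-$, $\TP$ or $(G_e)^\wedge_p$, let $G^{<b}$ be the unfolding of $\tau_{\leq2b-2}G$. We abbreviate the last of these to $G_e^{<b}$. By (d) there is a fiber sequence
$$
\TC^{<b}\to(\TC^-)^{<b}\to\TP^{<b},
$$
and $(\TC^-)^{<b}=\lim_eG_e^{<b}$.

Each $G^{<b}$ is a finite extension of a $(-2)$-truncated sheaf and of the unfoldings of $(\pi_{2i}G)[2i]$ for $0\leq i<b$. Since $(2b-2)+(1-n)\leq-1$, Lemma \ref{top} gives
$$
\tp(G^{<b}/p)\leq-1 .
$$
Thus $(G^{<b})_\fm$ is $(-1)$-truncated, and its $\pi_{-1}$ has no $p$-torsion. It follows that we have an injection
$$
\pi_{-1}(\TC^{<b})_\fm\hookrightarrow\pi_{-1}((\TC^-)^{<b})_\fm=\lim_e\pi_{-1}(G_e^{<b})_\fm .
$$

The trace $K\to(G_e)^\wedge_p$ factors through the uncompleted theory $G_e$. So the image of $\partial\bar x$ in $\pi_{-1}(G_e^{<b})_\fm$ comes from $\pi_{-1}(G_e)_\fm$. The latter group is $p$-power torsion, because the homotopy groups of $\THH_\fm$ are. Hence the image is zero for every $e$, and $\partial\bar x=0$. So $\bar x$ is the restriction of a class $y\in\pi_0\TC^{<b}(R)$.

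\smallskip
\emph{Step 2: $y=0$.} Choose a prime $\fp$ containing $p$ with $\dim R/\fp=1$, and let $F$ be its residue field. As $x$ has rank zero, its image in $K_0(F)$ is zero, and so $y$ maps to zero in $\pi_0\TC^{<b}(F)$. It suffices to show that
$$
\pi_0\TC^{<b}(R)\to\pi_0\TC^{<b}(F)
$$
is injective.

For $A=R$ or $A=F$ and $b\geq2$, facts (a) and (e) give a natural exact sequence
$$
0\to H^2(\Z_p(1)(A))\to\pi_0\TC^{<b}(A)\to\Z_p .
$$
For $b=1$ the same holds with the first term omitted. So we need only show that $H^2(\Z_p(1)(R))\to H^2(\Z_p(1)(F))$ is injective.

Let $B$ be the normalization of $R/\fp$. It is a discrete valuation ring whose residue field $k'$ is finite over $k$, because $R$ is complete. The map $\Br(B)\to\Br(F)$ is injective. So a class in $H^2(\Z_p(1)(R))$ that dies over $F$ also dies over $B$, and hence over $k'$. The kernel of $T_p\Br(k)\to T_p\Br(k')$ is killed by $[k':k]$, and a Tate module is torsion-free. The class therefore dies over $k$. By (b), applied to $(R,\fm)$, it is zero.
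\end{proof}

\subsection{Proof of Theorem \ref{annihilate}}
By Proposition \ref{charzero} we may assume that $k$ has characteristic $p>0$. By Lemma \ref{basic}(3) we may assume that $R$ is complete and $n\geq3$. Let $x\in K_0(Y)$ have rank zero, and let $\zeta\in\cN_0(Y)$. Put
$$
a=\lfloor(n-1)/2\rfloor,\qquad b=\lfloor n/2\rfloor,
$$
so that $a+b=n-1$.

The class $\zeta$ is $p$-power torsion and may be infinitely $p$-divisible, so we cannot simply complete at $p$. Instead we choose a power $q$ of $p$ that kills $\zeta$. Then $\zeta=\beta(\zeta')$ for some
$$
\zeta'\in\pi_1(\cN/q)(Y)=\pi_1(\hN/q)(Y),
$$
where $\beta:(\cN/q)[-1]\to\cN$ is the Bockstein.

We claim that $\zeta'$ lifts to $\Fil^a\hN/q$. Let $\mathcal E=(\hN/\Fil^a\hN)/q$. The graded piece $\gr^i\hN$ is a direct summand of $V\mapsto\Z_p(i)(V[\e])[2i]$, so Lemma \ref{top} gives
$$
\tp(\mathcal E)\leq2(a-1)+2-n\leq-1 .
$$
Also $\mathcal E(X)$ is $2$-connective, by Lemmas \ref{basic}(1) and \ref{conn}. In the exact sequence
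$$
\pi_1\mathcal E(X)\to\pi_1\mathcal E(Y)\to\pi_0\mathcal E_\fm
$$
both ends are therefore zero. This proves the claim.

By Theorem \ref{lefschetz}, $x\zeta'$ lifts to $\pi_1(\Fil^{n-1}\hN/q)(Y)$. Put $\cF=(\Fil^{n-1}\hN/q)[-1]$, and let $\gamma:\cF\to\cN$ be the map induced by $\beta$. Then $x\zeta=\beta(x\zeta')$ lies in the image of $\gamma:\pi_0\cF(Y)\to\cN_0(Y)$.

By Lemma \ref{conn}, $\cF$ is $(n-1)$-connective on affine open sets, so $\gamma$ factors through $\tau_{\geq n-1}\cN$. By \eqref{bottom}, it is enough to show that
\begin{equation}\label{last}
H^{n-1}(Y,\pi_{n-1}\cF)\to H^{n-1}(Y,\pi_{n-1}\cN)
\end{equation}
is zero. Let $\mathcal I$ be the image of the map of sheaves $\pi_{n-1}\cF\to\pi_{n-1}\cN$.

Let $A$ be the local ring at a generic point of $Y$. It is Artinian, and the stalks of $\cF$ and $\cN$ at this point are $\cF(A)$ and $\cN(A)$. If $p$ is a unit in $A$, then $\cF(A)=0$. Otherwise $p$ is nilpotent in $A$, and $\cN(A)=\hN(A)$ by Lemma \ref{basic}(2). In that case $\gamma$ factors through the Bockstein $\cF(A)\to\Fil^{n-1}\hN(A)$, whose target is $n$-connective by Lemma \ref{conn}. In both cases the stalk of $\mathcal I$ is zero.

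Thus $\mathcal I$ is a filtered union of subsheaves supported on closed sets of dimension at most $n-2$. Hence $H^{n-1}(Y,\mathcal I)=0$, the map \eqref{last} is zero, and $x\zeta=0$. \qed

\section{Vanishing of the Euler characteristic}\label{sec:euler}

We return to a hypersurface $R=Q/f$ of dimension $n$. Put
$$
U=\Spec(Q)\setminus\{\fm\},\qquad W=\Spec(Q[1/f])=U\setminus Y,
$$
and let $i:Y\to U$ and $j:W\to U$ be the inclusions.

\subsection{Results of Walker, Gabber and Thomason}
Let $(A,B)$ be a matrix factorization of $f$ with $M=\coker(A)$, and let $N$ have finite projective dimension on $Y$. The matrix $A$ and the element $f$ define classes in $K_1(W)$. Walker proves \cite[4.8]{Walker} that $\theta^R(M,N)$ is, up to sign, the image of $[A]\cup[f]$ under the composite
\begin{equation}\label{walker}
K_2(W)\xrightarrow{\ \partial\ }G_1(Y)\xrightarrow{\ \cap[N|_Y]\ }G_1(Y)\xrightarrow{\ \partial'\ }K_0(k)=\Z,
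\end{equation}
where $\partial$ and $\partial'$ are boundary maps of localization sequences.

Assume now that $Q$ is complete and $k$ is separably closed, and let $\ell\geq5$ be a prime invertible in $k$. Cohomology will be \'etale cohomology with coefficients in $\Z/\ell$. Gabber's affine Lefschetz theorem \cite[XV, \S1.2]{ILO} says that an affine open subset of an excellent strictly local scheme of dimension $d$ has no cohomology above degree $d$. Thus
\begin{equation}\label{affine}
H^s(W)=0\quad\text{for } s>n+1 .
\end{equation}
For a local complete intersection, cohomology with support in the closed point vanishes below the dimension \cite[1.1.1]{CS}. Applied to $R$ and to $Q$, this gives
\begin{equation}\label{local}
H^s(Y)=0\ \text{ for } 0<s<n-1,\qquad H^s(U)=0\ \text{ for } 0<s<n .
\end{equation}

Let $\cK=(L_{K(1)}K)/\ell$ be Bott inverted $K$-theory modulo $\ell$. The residue fields of $Q$ have uniformly bounded $\ell$-cohomological dimension \cite[XVIII$_{\mathrm A}$]{ILO}. So Thomason's theorem \cite[4.1]{Thomason}, as extended in \cite[4.3]{OR} and \cite{CM}, applies to $U$, $W$ and $Y$. On each of these schemes, $\cK$ is a Postnikov complete \'etale sheaf whose homotopy sheaves are $\Z/\ell$ in even degrees and zero in odd degrees. Truncations of $\cK$ below are taken in \'etale sheaves.

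\subsection{The numerical statement}

\begin{prop}\label{numerical}
Let $R$ be a hypersurface of even dimension $n$, and let $M$ and $N$ have finite projective dimension on $Y$. Then $\theta^R(M,N)=0$.
\end{prop}

\begin{proof}
If $n=0$, the two terms of $T(M)\otimes_RN$ have the same finite length. So assume $n\geq2$. Passing to the completion of the strict Henselization preserves lengths and the hypotheses on $M$ and $N$. We may thus assume that $Q$ is complete and $k$ is separably closed.

After replacing $M$ by an even syzygy, we have $M=\coker(A)$ as above, and $M$ is locally free on $Y$. Its rank $r$ is constant because $Y$ is connected. Put
$$
x=[M|_Y]-r\in K_0(Y),\qquad\alpha=[A]-r[f]\in K_1(W).
$$
The boundary of $\alpha$ in the $K_0$ of $U$ with supports in $Y$ is $\pm i_*x$. Fix $\ell$ as above, and use the same letters for the images of these classes in $\cK$.

The group $\pi_0\Gamma(Y,\tau_{\leq n-2}\cK)$ is built from the groups $H^s(Y)$ with $s$ even and $s\leq n-2$. By \eqref{local}, only $H^0(Y)$ contributes, and it records the rank. So $x$ lifts to $\pi_0\Gamma(Y,\tau_{\geq n}\cK)$.

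For a sheaf $\cF$ on $U$, put $\underline\Gamma_Y\cF=\fib(\cF\to j_*j^*\cF)$. Since $U$ is normal and $W$ is dense, $\underline\Gamma_Y(\Z/\ell)$ is $(-2)$-truncated. Hence $\underline\Gamma_Y(\tau_{\leq n}\cK)$ is $(n-2)$-truncated. Push-forward of perfect complexes along $i$ gives a map of sheaves $i_*\cK\to\underline\Gamma_Y\cK$. The composite
$$
i_*\tau_{\geq n}\cK\to i_*\cK\to\underline\Gamma_Y\cK\to\underline\Gamma_Y(\tau_{\leq n}\cK)
$$
is null, because its source is $n$-connective.

It follows that the image of $\alpha$ in $\pi_1\Gamma(W,\tau_{\leq n}\cK)$ has boundary zero, and so comes from $\pi_1\Gamma(U,\tau_{\leq n}\cK)$. That group is built from the $H^s(U)$ with $s$ odd and $s\leq n-1$, so it is zero by \eqref{local}. Therefore $\alpha$ lifts to $\pi_1\Gamma(W,\tau_{\geq n+2}\cK)$.

Multiplication by $[f]$ is a map of sheaves $\cK[1]\to\cK$ on $W$. It carries $(\tau_{\geq n+2}\cK)[1]$ into $\tau_{\geq n+3}\cK=\tau_{\geq n+4}\cK$. So $\alpha\cup[f]$ lifts to $\pi_2\Gamma(W,\tau_{\geq n+4}\cK)$. This group is built from the $H^s(W)$ with $s\geq n+2$, and is zero by \eqref{affine}. Since $[f]\cup[f]$ is killed by $2$, we conclude that $[A]\cup[f]$ is zero in $\pi_2\cK(W)$.

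The maps in \eqref{walker} are induced by maps of spectra, to which we may apply $L_{K(1)}(-)/\ell$. The resulting map $K_0(k)\to\pi_0\cK(k)$ is the reduction $\Z\to\Z/\ell$. Hence $\ell$ divides $\theta^R(M,N)$. This holds for infinitely many $\ell$, so $\theta^R(M,N)=0$.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The cokernels of $T(M)$ are maximal Cohen--Macaulay modules of finite projective dimension on $Y$, so they are locally free on $Y$. By Theorem \ref{annihilate} and Proposition \ref{reduction}, the complex $T(M)\otimes_RN$ has a finite length model $P'$. We have
$$
\len P'_0-\len P'_1=\chi(P')=\theta^R(M,N),
$$
and this is zero for even $n$ by Proposition \ref{numerical}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Put $M=\coker(E_1\to E_0)$ and $N=\coker(F_1\to F_0)$. These $R$-modules are locally free on $Y$. Regard $N$ as a factorization of $-f$ concentrated in even degree. The surjection $F\to N$ has contractible kernel, so
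$$
E\otimes_QF\to E\otimes_QN=T(M)\otimes_RN
$$
is a quasi-isomorphism. By Theorem \ref{main}, $E\otimes_QF$ has a finite length model, and its Euler characteristic is zero if $\dim R$ is even. Now apply \eqref{koszul}.
\end{proof}

We close by showing that the hypothesis of Theorem \ref{main} is needed for both modules.

\begin{ex}\label{sharp}
Let $S$ be a regular local ring of dimension three. By Proposition \ref{regular} there is a $P\in\mf^\fm(S,0)$ with $\chi(P)=0$ and $o(P)\neq0$. It has no finite length model.

Put $Q=S[[z,w]]$ and $R=Q/(zw)$, so that $\dim R=4$. Let $E$ be the tensor product of $P$ with the factorization $(z,w)$ of $zw$, and let $M$ be its cokernel. Then $E$ is contractible away from the closed point, so $M$ is locally free on $Y$. For $N=R/(w)$ we have
$$
T(M)\otimes_RN=P\otimes_S\bigl(S[[z]]\xrightarrow{\ z\ }S[[z]]\bigr),
$$
and the inclusion of constants gives an $S$-linear homotopy equivalence from $P$ to this complex. Hence $\theta^R(M,N)$ is defined and equals $\chi(P)=0$. But a finite length model of $T(M)\otimes_RN$ would be a finite length model of $P$ over $S$, so none exists.
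\end{ex}

\end{document}
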